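\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Uniqueness of coarse homology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a transformation of spectrum-valued coarse homology theories which is an equivalence on discrete spaces is an equivalence on every space of straight finite decomposition complexity. Neither additivity nor transfers are assumed. The theorem does not extend to spaces with property~A: it fails on spaces whose growth is only just faster than polynomial. It follows that property~A does not imply straight finite decomposition complexity. The same method shows that Thompson's groups do not have finite decomposition complexity.
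\end{abstract}

\keywords{Coarse homology, decomposition complexity, property A, coarse assembly map, Thompson's groups}

\maketitle

\section{Introduction}

A coarse homology theory is an invariant of the large-scale shape of a space that obeys analogues of the Eilenberg--Steenrod axioms. As in topology, one wants to know when a transformation between two such theories is an isomorphism as soon as it is one on the simplest spaces. Applied to an assembly map, a uniqueness theorem of this kind proves cases of the coarse Baum--Connes conjecture and its algebraic relatives. P.~Mitchener proved such a theorem for finite coarse $CW$-complexes in \cite{Mi}.

U.~Bunke and A.~Engel \cite{BE1} recast the axioms for spectrum-valued theories and added an axiom of continuity; we work in their setting. Building on \cite{Wr}, they proved uniqueness for spaces that have finite asymptotic dimension at each scale. In infinite dimensions, the best general result known to us concerns finite decomposition complexity (FDC). By \cite{BEKW} and \cite{BE2}, the coarse assembly map is an equivalence for spaces with FDC at each scale, provided that the theory is weakly additive, admits transfers, and has a compactly generated target. This result axiomatises the arguments of \cite{GTY} and \cite{RTY}.

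Our first theorem (Theorem \ref{unique}) removes the hypotheses of additivity and transfers, and replaces FDC by the \emph{straight} finite decomposition complexity (sFDC) of \cite{DZ}. A transformation that is an equivalence on discrete spaces is an equivalence on every space with sFDC at each scale. In particular, this covers all spaces with asymptotic property~C.

The statement one would most like to have is uniqueness for all spaces of bounded geometry with property~A. For operator $K$-theory the assembly map is an isomorphism on these spaces \cite{Yu}, so the counterexamples in \cite{HLS} and \cite{OAI} lie outside this class. Our second theorem (Theorem \ref{failure}) shows that the statement is false. We construct two countably additive theories and a transformation between them that is an equivalence on discrete spaces. For any function $\gamma$ tending to infinity, it fails to be an equivalence on some space with property~A whose balls of large radius $\rho$ have at most $\rho^{\gamma(\rho)}$ points. Uniqueness does hold for spaces of polynomial growth, so this growth bound cannot be improved.

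Together the two constructions give an obstruction to sFDC. We deduce that property~A does not imply sFDC, a question left open in \cite{DZ}. We also deduce that Thompson's groups $F$, $T$ and $V$ have neither FDC nor sFDC; the question of FDC for $F$ is raised in \cite{NR}.\footnote{Some things remain open here. We keep the assumption of a compactly generated target, we do not treat group actions as \cite{BEKW} does, and we do not know whether sFDC is strictly weaker than FDC. Our space with property~A is not a group, and it does not decide whether assembly in algebraic $K$-theory is an equivalence for such spaces.}

Section 2 recalls the axioms, and section 3 proves the uniqueness theorem. Section 4 constructs the new homology theory, and section 5 the counterexample. Sections 6 and 7 contain the applications to groups and to assembly maps.

\section{Coarse homology theories}

The definitions in this section are taken from \cite{BE1}.

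\begin{definition}
A \emph{space} is a set $X$ with a collection of \emph{entourages} in $X\times X$ and a collection of \emph{bounded} subsets. The entourages include the diagonal, and are closed under subsets, finite unions, inverses and compositions. The bounded sets include the points, and are closed under subsets, finite unions, and thickenings $B\mapsto U[B]$ by entourages. A \emph{morphism} is a map under which images of entourages are entourages and preimages of bounded sets are bounded.
\end{definition}

The letters $U$ and $V$ always denote symmetric entourages containing the diagonal. Thus $(X,U)$ is a graph, with path metric $d_U$. We write $X_U$ for $X$ with the same bounded sets and with the entourages generated by $U$. The product $X\otimes Y$ is generated by products of entourages and products of bounded sets.

Two morphisms $f,g\colon X\to Y$ are \emph{close} if the pairs $(f(x),g(x))$ form an entourage. A \emph{coarse equivalence} is a morphism that is invertible up to closeness. A space is \emph{discrete} if all its entourages lie in the diagonal. For a set $\Sigma$, we write $\Sigma_\delta$ for the discrete space whose bounded sets are the finite ones.

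A metric space, in which we allow infinite distances, is a space in the usual way. It has \emph{bounded geometry} if $\sup_x|B(x,\rho)|$ is finite for each $\rho$.

\begin{definition}
A \emph{coarse homology theory} is a functor $E$ from spaces to a cocomplete stable $\infty$-category, such as that of spectra, satisfying the following axioms.
\begin{itemize}
\item Invariance: $E$ takes coarse equivalences to equivalences.
\item Excision: $E(\emptyset)=0$, and whenever $X=A\cup B$ the following square is a pushout:\footnote{Given invariance, this is equivalent to the formulation with complementary pairs in \cite{BE1}.}
\[
\begin{array}{ccc}
\colim_V E(A\cap V[B])&\longrightarrow&E(A)\\
\downarrow&&\downarrow\\
\colim_V E(V[B])&\longrightarrow&E(X).
\end{array}
\]
\item Vanishing: $E(X)=0$ if $X$ is \emph{flasque}. This means that there is a morphism $f\colon X\to X$ close to the identity, such that each set $\bigcup_k(f^k\times f^k)(U)$ is an entourage and each bounded set is disjoint from some $f^k(X)$.
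\item Continuity: $\colim_U E(X_U)\to E(X)$ is an equivalence.
\end{itemize}
\end{definition}

A theory is \emph{strong} if the vanishing axiom still holds when $f$, instead of being close to the identity, induces the identity in every coarse homology theory. The \emph{free union} of spaces $X_j$ is their disjoint union, with entourages generated by arbitrary unions $\bigsqcup_j U_j$ and bounded sets generated by those of the $X_j$. A spectrum-valued theory is \emph{countably additive} if it takes countable free unions to products.

If each set $A\cap V[B]$ lies in a thickening of $A\cap B$, excision says that $E(X)$ is the pushout of $E(A)\leftarrow E(A\cap B)\to E(B)$. In particular $E(X)\simeq E(A)\oplus E(B)$ if no entourage joins $A$ to $B$. So if $C$ is a finite coarse component of a space $Y$, a class in $\pi_pE(X\otimes Y)$ has a \emph{component} at $C$, lying in $\pi_pE(X\otimes C)\cong\pi_pE(X)$.

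Our first observation is that the axioms already supply a substitute for transfers.

\begin{lemma}\label{transfer}
Let $F$ be a spectrum-valued coarse homology theory, and let $x\in\pi_pF(X)$. Then there is a class $\tilde x\in\pi_pF(X\otimes\N_\delta)$ all of whose components are equal to $x$.
\end{lemma}

\begin{proof}
Give $\N$ its usual metric, and let $I_j=[j^2,(j+1)^2]\cap\N$. Let $A$ be the union of the $I_j$ with $j$ even, and $B$ the union of those with $j$ odd. Then $Q=A\cap B$ is the set of positive squares. The space $X\otimes\N$ is flasque, so excision gives an equivalence
\[
F(X\otimes Q)\longrightarrow F(X\otimes A)\oplus F(X\otimes B).
\]
Let $y$ be the class that maps to $(x,0)$, where $x$ is placed on $X\otimes\{0\}$.

Write $Q_r$, $A_r$, $B_r$ for these sets with the entourages generated by their pairs of points at distance at most $r$. By continuity, for all large $r$ the class $y$ lifts to a class on $X\otimes Q_r$ whose images on $X\otimes A_r$ and $X\otimes B_r$ are still $x$ and $0$. Take $r=2k-1$ with $k$ even. The coarse components are then as follows:
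\begin{itemize}
\item for $Q_r$, the set $\{1,4,\ldots,k^2\}$ and the points $j^2$ with $j>k$;
\item for $A_r$, the set $I_0\cup I_2\cup\cdots\cup I_k$ and the $I_j$ with $j>k$ even;
\item for $B_r$, the set $I_1\cup I_3\cup\cdots\cup I_{k-1}$ and the $I_j$ with $j>k$ odd.
\end{itemize}
Let $y_0$ and $y_j$, for $j>k$, be the corresponding components of the lift. The components of its two images give
\[
y_0=0,\qquad y_0+y_{k+1}=x,\qquad y_j+y_{j+1}=0\quad(j>k).
\]
Hence $y_j=x$ for all odd $j>k$. Let $\tilde x$ be the summand of the lift over these points.
\end{proof}

\section{Decomposition complexity}

A family of subsets of a metric space is \emph{$R$-disjoint} if distinct members are at distance greater than $R$.

\begin{definition}
A metric space $X$ has \emph{sFDC} if for every sequence $R_1<R_2<\cdots$ there are families of subsets $\mathcal P_0=\{X\},\mathcal P_1,\ldots,\mathcal P_k$ such that:
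\begin{itemize}
\item each member of $\mathcal P_{i-1}$ is the union of two $R_i$-disjoint subfamilies of $\mathcal P_i$;
\item the set $\bigcup_{P\in\mathcal P_k}P\times P$ is an entourage of $X$.
\end{itemize}
A space $X$ has \emph{sFDC at each scale} if, for every $U$, such families exist with disjointness measured in the metric $d_U$.
\end{definition}

Both FDC and asymptotic property~C imply sFDC \cite{DZ}. A metric space with sFDC has sFDC at each scale, because its metric is at most a constant multiple of $d_U$. So does any space $X$ such that $X_U$ has FDC for a cofinal set of entourages $U$. The property passes to subspaces.

We shall use decompositions whose pieces overlap. The thickening that produces them is the one used to construct binary covers in \cite{DZ}. A \emph{partial equivalence} on a set is a symmetric transitive relation $T$; its \emph{domain} consists of the points $x$ with $(x,x)\in T$. We index such relations by words in the letters $0$ and $1$, and write $\epsilon$ for the empty word.

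\begin{definition}
Fix an entourage $U$ of $X$. A \emph{tower} with \emph{widths} $(n_1,\ldots,n_k)$ consists of partial equivalences $T_\omega$ on $X$, for words $\omega$ of length at most $k$. We require that $T_\epsilon=X\times X$, and that $T_\omega$ is an entourage of $X$ when $\omega$ has length $k$. For $\omega$ of length $i-1<k$ and $e\in\{0,1\}$, we require:
\begin{enumerate}
\item $T_{\omega e}\subseteq T_\omega$;
\item $T_\omega\cap U^{n_i}\subseteq T_{\omega0}\cup T_{\omega1}$;
\item a pair in $T_\omega\cap U^{n_i}$ lies in $T_{\omega e}$ if both its points are in the domain of $T_{\omega e}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{towers}
Suppose $X$ has sFDC at each scale. Then every infinite sequence $(n_i)$ of positive integers has an initial segment that is the sequence of widths of a tower.
\end{lemma}

\begin{proof}
Put $\rho_i=n_1+\cdots+n_i$, and decompose $X$ using $R_i=3\rho_i$. The pieces form a tree with root $X$. Label the root by $\epsilon$. If a piece has label $\omega$, label the members of its two disjoint families by $\omega0$ and $\omega1$ respectively. Put $X^+=X$, and for a child $Q$ of $P$ at level $i$ put
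\[
Q^+=P^+\cap U^{\rho_i}[Q].
\]
The thickenings of two children of $P$ with the same label are at distance greater than $\rho_i\geq n_i$. By induction, the thickenings of all pieces with a given label $\omega$ are disjoint. Let $T_\omega$ be the union of the sets $P^+\times P^+$ over these pieces.

Conditions (1) and (3) follow at once, and the relations at the last level are entourages. For (2), let $x,y\in P^+$ with $d_U(x,y)\leq n_i$. The point $x$ is within $\rho_{i-1}$ of some child $Q$ of $P$, so both points lie in $Q^+$.
\end{proof}

As in \cite{GTY}, \cite{RTY} and \cite{BEKW}, we decompose many copies of a space at once and pass to germs at infinity. Let $F$ be a spectrum-valued coarse homology theory. A \emph{space over} a set $\Sigma$ is a space $Z$ with a map to $\Sigma$ such that no entourage joins different fibres. We write $Z[\Sigma']$ for the part over a subset $\Sigma'$. Given a function $\ell\colon\Sigma\to\N\cup\{\infty\}$, put
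\[
\overline F(Z)=\cofib\Bigl(\colim_N F(Z[\ell<N])\to F(Z)\Bigr).
\]
The functor $\overline F$ inherits excision and continuity. There is a natural splitting
\[
F(Z)\simeq F(Z[\ell<N])\oplus F(Z[\ell\geq N]).
\]
So $\overline F$ inverts any morphism over $\Sigma$ that is a coarse equivalence over some set $\{\ell\geq N\}$. Moreover, a class that vanishes in $\pi_p\overline F(Z)$ has zero component over some set $\{\ell\geq N\}$. The last statement also holds for finite colimits of spectra of the form $F(Z)$, taken along morphisms over $\Sigma$.

If $T$ is a partial equivalence on $Z$, let $Z|T$ be its domain, with the induced bounded sets and with those entourages of $Z$ that are contained in $T$.

\begin{lemma}\label{germs}
Let $T_0$ and $T_1$ be partial equivalences on a space $Z$ over $\Sigma$, with domains $A$ and $B$, where $Z=A\cup B$. Suppose that for each $V$ there is an $N$ such that, over $\{\ell\geq N\}$,
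\[
V\subseteq T_0\cup T_1,\qquad V\cap(A\times A)\subseteq T_0,\qquad V\cap(B\times B)\subseteq T_1.
\]
Then $\overline F(Z)$ is the pushout of
\[
\overline F(Z|T_0)\longleftarrow\overline F(Z|T_0\cap T_1)\longrightarrow\overline F(Z|T_1).
\]
\end{lemma}

\begin{proof}
Fix $V$. Over $\{\ell\geq N\}$ every pair in $V$ lies in $A$ or in $B$, so there $A\cap V[B]\subseteq V[A\cap B]$. Hence $\overline F$ inverts the inclusion $A\cap B\to A\cap V[B]$. By excision, $\overline F(Z)$ is the pushout of $\overline F(A)\leftarrow\overline F(A\cap B)\to\overline F(B)$.

Now let $V$ be an entourage of $A$. The morphism $A_{V\cap T_0}\to A_V$ is an isomorphism over some set $\{\ell\geq N\}$, so $\overline F$ inverts it. The sets $V\cap T_0$ are cofinal among the entourages of $Z|T_0$. By continuity, $\overline F(Z|T_0)\to\overline F(A)$ is an equivalence. The same argument applies to $B$ and to $A\cap B$.
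\end{proof}

The Mayer--Vietoris arguments for FDC choose each new scale after the previous decomposition is known. This is not possible under sFDC. We therefore choose all the scales first, while keeping every tower available.

\begin{theorem}\label{unique}
Let $\tau\colon E\to E'$ be a natural transformation of coarse homology theories with values in a compactly generated stable $\infty$-category. Suppose that $\tau$ is an equivalence on discrete spaces. Then $\tau$ is an equivalence on every space $X$ that has sFDC at each scale.
\end{theorem}

\begin{proof}
For a compact object $P$, the mapping spectrum $F=\operatorname{map}(P,\cofib\tau)$ is a coarse homology theory that vanishes on discrete spaces. We must show that $F(X)=0$. By continuity, it suffices to show that each class $x\in\pi_pF(X_U)$ maps to zero in $\pi_pF(X)$.

Let $\Sigma$ be the countable set of sequences $\sigma=(n_1,\ldots,n_k)$ that are the widths of some tower, and choose one tower for each $\sigma$. Extend it to longer words by putting $T_{\omega0}=T_\omega$, $T_{\omega1}=\emptyset$, and $n_i=\infty$ for $i>k$. At the new levels, conditions (2) and (3) hold for every power of $U$. Each $n_i$ is now a function on $\Sigma$.

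Let $W=X_U\otimes\Sigma_\delta$. By Lemma \ref{transfer} there is a class $\tilde x\in\pi_pF(W)$ with all components equal to $x$. The chosen towers define partial equivalences $T_\omega$ on $W$, fibre by fibre. For a finite set $S$ of words, put $T_S=T_\epsilon\cap\bigcap_{\omega\in S}T_\omega$.

For a finite set $\Omega$ of words and a subset $\Sigma'\subseteq\Sigma$, let $G(\Omega,\Sigma')$ be the total cofibre of the cube
\[
S\longmapsto F_S=F\bigl((W|T_S)[\Sigma']\bigr),\qquad S\subseteq\Omega.
\]
The terminal vertex is $F_\emptyset=F(W[\Sigma'])$. Say that $(\Omega,\Sigma')$ \emph{kills $x$} if the component of $\tilde x$ over $\Sigma'$ maps to zero in $\pi_pG(\Omega,\Sigma')$. The pair $(\{\epsilon\},\Sigma)$ kills $x$, since its total cofibre is zero.

Suppose $(\Omega,\Sigma')$ kills $x$. Let $\omega\in\Omega$ have length $i-1$, with $\omega0,\omega1\notin\Omega$, and let $\Omega'$ be obtained by replacing $\omega$ with $\omega0$ and $\omega1$. We claim that $(\Omega',\Sigma'\cap\{n_i\geq N\})$ kills $x$ for some $N$.

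Total cofibres can be computed one direction at a time. So $G(\Omega',\Sigma')$ and $G(\Omega,\Sigma')$ are the total cofibres, over $S\subseteq\Omega\setminus\{\omega\}$, of
\[
\cofib\bigl(F_{S\cup\{\omega0\}}\sqcup_{F_{S\cup\{\omega0,\omega1\}}}F_{S\cup\{\omega1\}}\to F_S\bigr)
\quad\text{and}\quad
\cofib\bigl(F_{S\cup\{\omega\}}\to F_S\bigr)
\]
respectively. By condition (1), the pushout maps to $F_{S\cup\{\omega\}}$, naturally in $S$. This gives a map $G(\Omega',\Sigma')\to G(\Omega,\Sigma')$ compatible with the maps from $F_\emptyset$.

By conditions (2) and (3), Lemma \ref{germs} applies to the space $(W|T_{S\cup\{\omega\}})[\Sigma']$, the relations $T_{S\cup\{\omega e\}}$, and the function $\ell=n_i$. So this map becomes an equivalence when $F$ is replaced by $\overline F$. The image of $\tilde x$ in $\pi_pG(\Omega',\Sigma')$ therefore vanishes after that replacement, and so has zero component over some set $\{n_i\geq N\}$. This proves the claim.

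Apply the claim $2^{i-1}$ times at level $i$, for $i=1,2,\ldots$ in turn. We obtain an infinite sequence of positive integers $N_1,N_2,\ldots$ such that, for every $k$, the pair
\[
\bigl(\{0,1\}^k,\ \{n_1\geq N_1,\ldots,n_k\geq N_k\}\bigr)
\]
kills $x$. By Lemma \ref{towers}, some $\sigma=(N_1,\ldots,N_k)$ belongs to $\Sigma$. Taking components at $\sigma$, we see that $x$ maps to zero in the total cofibre of the cube $S\mapsto F(X_U|T_S)$, where $S\subseteq\{0,1\}^k$ and we use the tower of $\sigma$. Hence it maps to zero in the total cofibre of the cube $S\mapsto F(X|T_S)$.

For non-empty $S$ the relation $T_S$ is an entourage of $X$. Choosing one point in each class shows that $X|T_S$ is coarsely equivalent to a discrete space, so $F(X|T_S)=0$. The last total cofibre is thus $F(X)$, and $x$ maps to zero there.
\end{proof}

\begin{corollary}\label{proper}
If $X$ is a proper metric space, it is enough in Theorem \ref{unique} that $\tau$ be an equivalence on $\N_\delta$. If moreover both theories are spectrum-valued and countably additive, it is enough that $\tau$ be an equivalence on a point.
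\end{corollary}

\begin{proof}
Replace $X$ by a maximal $1$-separated subset. It is countable, and its bounded sets are finite. Each discrete space used in the proof is then finite or isomorphic to $\N_\delta$, and so gives a summand of $F(\N_\delta)$. Finally, $\N_\delta$ is a free union of points.
\end{proof}

\section{Gauged homology}

From now on, chain complexes are over $\F$, non-negatively graded and augmented, and chain maps preserve the augmentation. A complex is \emph{based} if it comes with a basis, whose elements we call \emph{cells}.

We use the method of acyclic carriers in the following form. A \emph{carrier} assigns to each cell $c$ a subcomplex $\Gamma(c)$ of a target complex, with $\Gamma(c')\subseteq\Gamma(c)$ whenever $c'$ occurs in $\partial c$. Let $j\geq-1$.
\begin{itemize}
\item A chain map carried by $\Gamma$ in degrees at most $j$ extends to a carried chain map if $\widetilde H_{n-1}(\Gamma(c))=0$ for all cells $c$ of degree $n>j$.
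\item Two carried chain maps that agree in degrees at most $j$ are joined by a carried homotopy if $\widetilde H_n(\Gamma(c))=0$ for all cells $c$ of degree $n>j$.
\end{itemize}

For a graph $(X,U)$, let $C(X,U)$ be the usual complex whose $n$-cells are the tuples $(x_0,\ldots,x_n)$ of pairwise $U$-related points. The \emph{support} of a tuple is its set of entries. We now define a variant in which cells of high degree may be large, while cells of low degree stay small.

\begin{definition}
A \emph{gauge} is a strictly increasing sequence of integers $s=(s_0,s_1,\ldots)$ with $s_0\geq2$. We define a based complex $K(X,U,s)$, and a \emph{support} for each cell, by induction on degree. For $P\subseteq X$, write $K(P)$ for the span of the cells supported in $P$.
\begin{itemize}
\item The $0$-cells are the points $x$, with support $\{x\}$ and augmentation $1$.
\item An $(n+1)$-cell is a pair $(P,z)$, where $P$ is a non-empty connected subset of the graph with $|P|\leq s_n$, and $z$ is a reduced $n$-cycle of $K(P)$. Its support is $P$ and its boundary is $z$.
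\end{itemize}
\end{definition}

The complex $K(P)$ is the one obtained by applying the construction to the induced graph on $P$. Enlarging $U$ or $s$ gives an inclusion of based complexes. A map of graphs $f$ acts functorially, by $f_*(P,z)=(f(P),f_*z)$. Since $s_{n-1}\geq n+1$, there is a natural chain map
\[
\tau\colon C(X,U)\to K(X,U,s),
\]
which is the identity in degree $0$ and is given in higher degrees by $\tau(c)=(\supp c,\tau\partial c)$.

\begin{lemma}\label{acyclic}
Let $P\subseteq X$ be finite.
\begin{enumerate}
\item If $P$ is non-empty and connected, then $\widetilde H_0(K(P))=0$.
\item If $n\geq1$ and $|P|\leq s_n$, then $H_n(K(P))=0$.
\item If $P$ is a non-empty clique, then $K(P)$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Each edge $\{x,y\}$ gives a $1$-cell with boundary $x+y$, which proves (1). Supports are connected, so an $n$-cycle is a sum of cycles on the components of $P$. Each of these bounds a cell, which proves (2).

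For (3), fix $v\in P$. Define a contraction of the augmented complex inductively by $h(1)=v$ and $h(c)=(\supp c\cup\{v\},\,c+h\partial c)$. This pair is a cell because the gauge is strictly increasing.
\end{proof}

Now let $X$ be a space. A formal sum of $n$-cells is \emph{locally finite} if each bounded set meets the supports of only finitely many of its cells. Write $\widehat C$ and $\widehat K$ for the complexes of locally finite chains, and put
\[
\mathcal C(X)=\bigcup_U\prod_{n\geq0}\widehat C_n(X,U),\qquad
\mathcal K(X)=\bigcup_{U,s}\prod_{n\geq0}\widehat K_n(X,U,s).
\]
These are vector spaces with a differential, and are strictly functorial in $X$. Regard each as a $\Z$-graded complex with the same term in every degree.

\begin{definition}
Let $E_C(X)$ and $E_K(X)$ be the Eilenberg--Mac Lane spectra of $\mathcal C(X)$ and $\mathcal K(X)$. Thus, for every $p$,
\[
\pi_pE_C(X)=\colim_U\prod_nH_n\widehat C(X,U),\qquad
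\pi_pE_K(X)=\colim_{U,s}\prod_nH_n\widehat K(X,U,s).
\]
We call $E_K$ \emph{gauged homology}.
\end{definition}

The maps obtained from carriers in the next three lemmas take a cell to a finite chain lying in its support, or in the images of its support under two morphisms. They therefore extend to locally finite chains.

\begin{lemma}\label{invariance}
The functors $E_C$ and $E_K$ satisfy invariance, continuity, and the strong form of the vanishing axiom.
\end{lemma}

\begin{proof}
Continuity is immediate. Let $f$ and $g$ be close morphisms, and fix $U$ and $s$. For a large enough entourage $U'$, the set $f(P)\cup g(P)$ is $U'$-connected whenever $P$ is $U$-connected. It has at most $2|P|$ points. By Lemma \ref{acyclic}, the carrier
\[
\Gamma(c)=K\bigl(f(\supp c)\cup g(\supp c),U',2s\bigr)
\]
gives a homotopy from $f_*$ to $g_*$. For $E_C$, choose $U'$ so that $f(P)\cup g(P)$ is a clique whenever $P$ is, and argue in the same way. This proves invariance.

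Let $f$ be as in the vanishing axiom, and let $U'$ contain all the sets $(f^k\times f^k)(U)$. Each bounded set meets only finitely many of the sets $f^k(X)$. So $S=\sum_{k\geq0}f^k_*$ is a chain map $\widehat K(X,U,s)\to\widehat K(X,U',s)$, and similarly for $\widehat C$. In the colimit we have $S=1+f_*S$. If $f_*$ is the identity on homology, the homology is zero. This argument gives both forms of the vanishing axiom.
\end{proof}

\begin{lemma}\label{excision}
The functors $E_C$ and $E_K$ satisfy excision.
\end{lemma}

\begin{proof}
Let $X=A\cup B$. Inside $\mathcal K(X)$ we have $\mathcal K(A)\cap\mathcal K(V[B])=\mathcal K(A\cap V[B])$. So we must show that the inclusion
\[
\bigcup_V\bigl(\mathcal K(A)+\mathcal K(V[B])\bigr)\subseteq\mathcal K(X)
\]
is a quasi-isomorphism. For $\mathcal C$ the corresponding inclusion is an equality, since every $U$-clique lies in $A$ or in $U[B]$.

Put $L(U,s,V)=K(A,U,s)+K(V[B],U,s)$. Fix $U$ and $s$, let $V$ be any entourage containing $U^{s_1}$, and put $s'_n=s_{n+1}$. For a cell $c$ of $K(X,U,s)$ with support $P$, let
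\[
\Gamma(c)=K(P\cap A,U,s')+K(P\cap V[B],U,s')\subseteq L(U,s',V).
\]
If $c$ has degree at most $2$, then $P$ lies in $A$ or in $V[B]$, so $c\in\Gamma(c)$. If $c$ has degree $n\geq3$, then $|P|\leq s'_{n-2}$. By Lemma \ref{acyclic}, the two summands and their intersection have no homology in degrees $n-2$ and above. The Mayer--Vietoris sequence shows that $H_j(\Gamma(c))=0$ for $j\geq n-1$.

The identity in degrees at most $2$ therefore extends to a chain map
\[
\varphi\colon K(X,U,s)\to L(U,s',V)
\]
carried by $\Gamma$. The restriction of $\varphi$ to $L(U,s,V)$ is homotopic to the inclusion, since both are carried by $\Gamma$ and they agree in degrees at most $2$. As a map to $K(X,U,s')$, the map $\varphi$ is homotopic to the inclusion by the carrier $K(P,U,s')$. These two homotopies give injectivity and surjectivity on homology in the colimit.
\end{proof}

\begin{lemma}\label{additive}
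The functors $E_C$ and $E_K$ are countably additive.
\end{lemma}

\begin{proof}
Let $X$ be the free union of spaces $X_0,X_1,\ldots$. For $U=\bigsqcup_jU_j$, the locally finite chains on $X$ are the product of those on the $X_j$. This proves the result for $E_C$. For $E_K$ we must also replace a sequence of gauges by a single one.

Suppose we are given entourages $U_j$ and gauges $t^j$. Choose a gauge $s$ with $s_n\geq t^j_n$ whenever $j\leq n$. Let $U'_j$ be the power of $U_j$ with exponent $t^j_j$. Consider an $n$-cell of $K(X_j,U_j,t^j)$ with support $P$. If $n\leq j+1$, then $P$ is a $U'_j$-clique. Otherwise $|P|\leq s_{n-1}$. In both cases $K(P,U'_j,s')$ has no reduced homology in degrees $n-1$ and above, for any $s'\geq s$.

Hence there is a chain map
\[
\varphi_j\colon K(X_j,U_j,t^j)\to K(X_j,U'_j,s)
\]
that does not increase supports. It becomes homotopic to the inclusion once $s$ is enlarged to dominate $t^j$. Applying the $\varphi_j$ shows that $\pi_pE_K(X)\to\prod_j\pi_pE_K(X_j)$ is surjective.

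For injectivity, take a class on $X$ defined with a gauge $t$, and suppose that its $j$-th component vanishes at the stage $(U_j,t^j)$, where $t^j\geq t$. Then $s\geq t^0\geq t$. By the same carriers, the restriction of $\varphi_j$ to $K(X_j,U_j,t)$ is homotopic to the inclusion into $K(X_j,U'_j,s)$. So the class vanishes at the stage $(\bigsqcup_jU'_j,s)$.
\end{proof}

\begin{theorem}\label{theories}
The functors $E_C$ and $E_K$ are strong, countably additive coarse homology theories. The natural transformation $\tau\colon E_C\to E_K$ is an equivalence on discrete spaces.
\end{theorem}

\begin{proof}
Only the last statement remains. For a point both complexes are acyclic, so $\tau$ is a chain homotopy equivalence. For a discrete space, apply the homotopy inverse and the homotopies at each point separately.
\end{proof}

\section{Spaces of slow growth}

To see that $\tau$ is not always an equivalence, we use chain complexes over metric spaces, in the spirit of \cite{KK} and \cite{Ma}.

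\begin{definition}
A \emph{complex over} a metric space $Y$, with \emph{control} $r=(r_1,r_2,\ldots)$, is a based complex $D$ with a \emph{location} $p(c)\in Y$ for each cell $c$. We require that $0$-cells have augmentation $1$, and that every cell in the boundary of an $n$-cell $c$ is located within $r_n$ of $p(c)$. A chain map between complexes over $Y$ is \emph{controlled} if, in each degree, it moves locations by a bounded amount.
\end{definition}

Write $\widehat D$ for the chains with finitely many cells located in each bounded set. Controlled maps extend to these chains. The complexes $C(Y,U)$ and $K(Y,U,s)$ are complexes over $Y$, with each cell located at a point of its support. The coarse homology of $Y$ with coefficients in $\F$ is
\[
HX_n(Y)=\colim_UH_n\widehat C(Y,U).
\]

Put $b_n=r_1+\cdots+r_n$. Assign to an $n$-cell $c$ the acyclic complex of all tuples in the ball $B(p(c),b_n)$. This is a carrier, and it gives a homomorphism
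\[
\lambda\colon H_n\widehat D\to HX_n(Y).
\]
Using larger balls as carriers, we see that $\lambda$ is independent of choices and commutes with controlled chain maps and with inclusions of metric spaces. For $D=C(Y,U)$ it is the canonical map. We call a class \emph{essential} if its image under $\lambda$ is non-zero.

\begin{proposition}\label{obstruction}
Let $X$ be a metric space of bounded geometry. Suppose $X$ is partitioned into subsets $X_m$, indexed by an infinite set of positive integers, with $d(X_m,X\setminus X_m)\to\infty$. Suppose that each $X_m$ carries a complex $D^m$ with an essential class of degree $m$, and that the control $r$ is the same for all $m$. Then $\tau\colon\pi_0E_C(X)\to\pi_0E_K(X)$ is not surjective.
\end{proposition}

\begin{proof}
Let $U$ consist of the pairs at distance at most $r_1$. Choose a gauge $s$ such that every ball of radius $b_{n+1}$ has at most $s_n$ points. To an $n$-cell $c$ of $D^m$ assign the complex
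\[
K\bigl(X_m\cap B(p(c),b_n),U,s\bigr).
\]
By Lemma \ref{acyclic} it has no reduced homology in degree $n-1$. We obtain a controlled chain map $D^m\to K(X_m,U,s)$, and so an essential class $z_m\in H_m\widehat K(X_m,U,s)$. Since $U$ and $s$ do not depend on $m$, the sequence $(z_m)$, extended by zero in the other degrees, defines an element of $\pi_0E_K(X)$.

Suppose this element is in the image of $\tau$. Then there are $U'\supseteq U$, $s'\geq s$, and classes $h_m\in H_m\widehat C(X,U')$ such that $\tau h_m=z_m$ in $H_m\widehat K(X,U',s')$ for every $m$.

By bounded geometry, the flag complex of the graph $(X,U')$ is finite-dimensional. Its simplicial chain complex is homotopy equivalent to $C(X,U')$ by maps and homotopies that do not increase supports. So $h_m=0$ for large $m$. Also, for large $m$ no pair in $U'$ joins $X_m$ to its complement, so $\widehat K(X_m,U',s')$ is a direct summand of $\widehat K(X,U',s')$. Thus $z_m$ vanishes in $H_m\widehat K(X_m,U',s')$, which is impossible as $z_m$ is essential.
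\end{proof}

We now construct subsets of $\Z^m$ that are very sparse at small scales but still carry the fundamental class of $\R^m$.\footnote{Subsets of Euclidean spaces cut out by lattice conditions on the coordinates were used in \cite{WZ} to study transfinite asymptotic dimension.} Fix integers $1=a_0<a_1<\cdots$ such that $2a_i$ divides $a_{i+1}$. Let $L_i$ be the set of odd multiples of $a_i$. These sets are pairwise disjoint.

\begin{definition}
Let $X_m\subseteq\Z^m$ be the set of points that have one coordinate in each of $L_0,\ldots,L_{m-1}$. We give it the metric of the supremum norm $\|\cdot\|$.
\end{definition}

\begin{lemma}\label{growth}
Let $\rho$ be a positive integer, and let $I$ be the least index with $a_I>2\rho$. Then a ball of radius $\rho$ in $X_m$ has at most $(2\rho+1)^{2I}$ points.
\end{lemma}

\begin{proof}
This is clear if $m\leq I$, so let $m>I$ and $x\in X_m$. For $I\leq i<m$, let $J_i$ be the set of indices $j$ such that $x_j$ is within $\rho$ of $L_i$. These $m-I$ sets are non-empty. They are disjoint, because distinct multiples of $a_I$ are more than $2\rho$ apart. So at least $m-2I$ of them are singletons.

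Let $y\in X_m$ with $\|y-x\|\leq\rho$. If $J_i=\{j\}$, then both $x_j$ and $y_j$ lie in $L_i$, and hence are equal. So all but at most $2I$ coordinates are constant on the ball.
\end{proof}

\begin{lemma}\label{cycle}
There is a complex over $X_m$, with control $r_n=6a_{n-1}$, that has an essential class of degree $m$.
\end{lemma}

\begin{proof}
Give $\R^m$ its cell structure by unit cubes. Let $M_i$ be the set of points with some coordinate in $L_i$. Its complement is a disjoint union of open cubes of side $2a_i$, which we call \emph{$i$-boxes}. For $0\leq n\leq m$, put
\[
Y_n=M_n\cap M_{n+1}\cap\cdots\cap M_{m-1}.
\]
Then $Y_n$ is a subcomplex of dimension $n$, and $Y_0=X_m$, $Y_m=\R^m$. For $n\geq1$, each point of $Y_n$ is within $a_{n-1}$ of $X_m$: keep one coordinate in each of $L_n,\ldots,L_{m-1}$, and move the other $n$ coordinates to nearest points of $L_0,\ldots,L_{n-1}$.

Let $D_0$ be the span of the points of $X_m$. For $1\leq n\leq m$, let $D_n$ consist of the finite cubical $n$-chains in $Y_n$ whose boundary lies in $Y_{n-1}$. These form a subcomplex $D$ of the cubical chain complex.

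An $n$-cube of $Y_n$ is not contained in $M_{n-1}$, since $Y_n\cap M_{n-1}=Y_{n-1}$ has dimension $n-1$. So its interior lies in a single $(n-1)$-box $Q$, and a chain $c\in D_n$ splits accordingly as $\sum_Qc_Q$. If a face is not contained in $M_{n-1}$, then all cubes containing it have their interiors in the same box. It follows that each $\partial c_Q$ lies in $Y_{n-1}$. Thus $D_n$ is a direct sum of finite-dimensional spaces $D_n(Q)$.

Choose a basis of each $D_n(Q)$. Locate each basis element $c$ at a point of $X_m$ within $a_{n-1}$ of one of its cubes, and locate each $0$-cell at itself. All of $c$ lies within $3a_{n-1}$ of $p(c)$. If $n\geq2$ and $c'$ occurs in $\partial c$, then $c'$ belongs to an $(n-2)$-box whose closure meets $c$. So
\[
\|p(c)-p(c')\|\leq3a_{n-1}+3a_{n-2}\leq6a_{n-1}.
\]
The bound for $n=1$ is clear. Hence $D$ has the stated control.

The sum of the unit $m$-cubes in an $(m-1)$-box lies in $D_m$. Summing over all boxes, we see that the fundamental cycle $[\R^m]$ is a cycle of $\widehat D$. The inclusion of $D$ in the cubical chain complex is a controlled map over $\Z^m$, so it remains to check that $\lambda[\R^m]\neq0$ in $HX_m(\Z^m)$.

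Carrying each tuple by the smallest rectangular box containing it gives a chain map from tuples to cubical chains. Its composite with the chain map defining $\lambda$ is homotopic to the identity, using balls of the supremum norm as carriers. Finally, $[\R^m]$ is not a boundary, as there are no $(m+1)$-cubes.
\end{proof}

\begin{theorem}\label{failure}
Let $\gamma\colon\N\to\R$ be any function tending to infinity. Then there is a metric space $X$, with finite distances and bounded geometry, such that:
\begin{itemize}
\item $\sup_x|B(x,\rho)|\leq\rho^{\gamma(\rho)}$ for all large integers $\rho$;
\item $X$ has property~A;
\item $\tau\colon E_C(X)\to E_K(X)$ is not an equivalence.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $\gamma(\rho)\leq\log\rho$ for $\rho\geq1$. For $i\geq1$, choose $a_i$ so large that $\gamma(\rho)\geq4i+6$ whenever $4\rho\geq a_i$. Let $X=\bigsqcup_{m\geq1}X_m$. For $x\in X_m$ and $y\in X_{m'}$ with $m\neq m'$, put
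\[
d(x,y)=\|x\|+\|y\|+m+m'.
\]

A ball of radius $\rho$ meets at most $\rho+1$ of the sets $X_m$, each in a set of diameter at most $2\rho$. Let $I$ be the least index with $a_I>4\rho$. By Lemma \ref{growth}, for $\rho\geq\max(5,a_1)$ the ball has at most
\[
(\rho+1)(4\rho+1)^{2I}\leq\rho^{4I+2}\leq\rho^{\gamma(\rho)}
\]
points. The last step uses $a_{I-1}\leq4\rho$.

A discrete metric space whose balls obey a uniform subexponential bound has property~A \cite[Theorem 6.1]{Tu}. The last statement follows from Lemma \ref{cycle} and Proposition \ref{obstruction}.
\end{proof}

The growth bound is optimal. Suppose $\sup_x|B(x,\rho)|$ is bounded by a polynomial. Then each graph $(X,U)$ has polynomial growth, and so has finite asymptotic dimension by a theorem of P.~Papasoglu \cite{Pa}; see also \cite{BY}. Theorem \ref{unique} therefore applies to $X$.

\begin{corollary}
There is a metric space of bounded geometry and subexponential growth that has property~A but not sFDC. In particular, it has neither FDC nor asymptotic property~C.
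\end{corollary}

\begin{proof}
Combine Theorems \ref{unique}, \ref{theories} and \ref{failure}.
\end{proof}

\section{Groups of type $FP_\infty$}

A group is of type $FP_\infty$ over $\F$ if the trivial module $\F$ has a resolution by finitely generated free modules over the group ring. Such a group is finitely generated, and we give it a word metric. The next result is a coarse counterpart of P.~Kropholler's theorem \cite{Kr} that torsion-free hierarchically decomposable groups of type $FP_\infty$ have finite cohomological dimension.

\begin{theorem}
Let $G$ be a group of type $FP_\infty$ over $\F$ that has sFDC. Then there is an integer $N$ such that $HX_m(Y)=0$ for all $m>N$ and all subsets $Y\subseteq G$. In particular, $\Z^m$ does not coarsely embed in $G$ for $m>N$.
\end{theorem}

\begin{proof}
Let $D$ be a free resolution of finite type with $D_0=\F G$. Its cells are the translates $gc$ of the free generators, and we locate $gc$ at $g$. Then $D$ is a complex over $G$, with some control $r$.

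Up to translation, there are only finitely many $n$-chains located in a ball of radius $\rho$. So every reduced $n$-cycle located in such a ball bounds a chain located in a concentric ball whose radius depends only on $n$ and $\rho$. By induction on degree, for each $Y\subseteq G$ and each $U$ there is a controlled chain map $\psi\colon C(Y,U)\to D$.

Suppose that $h\in H_m\widehat C(Y,U)$ is essential. Let $e$ bound the distance by which $\psi$ moves locations in degrees at most $m$. Let $D^m\subseteq D$ be spanned, in each degree $n\leq m$, by the cells located within $e+r_{n+1}+\cdots+r_m$ of $Y$. This is a complex with control $r$ over a bounded neighbourhood $Z_m$ of $Y$. The inclusion $Y\to Z_m$ is a coarse equivalence, and $\psi$ maps the $m$-skeleton of $C(Y,U)$ into $D^m$. So a cycle representing $h$ is sent to an essential cycle of $\widehat{D^m}$.

If this happens for infinitely many $m$, let $X$ be the disjoint union of the sets $Z_m$, placed at infinite distance from each other. It has bounded geometry. It has sFDC, since a decomposition of $G$ restricts to all the $Z_m$ at once. By Theorems \ref{unique} and \ref{theories}, $\tau$ is an equivalence on $X$. This contradicts Proposition \ref{obstruction}.

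The last statement follows because $HX_m(\Z^m)\neq0$.
\end{proof}

Thompson's groups $F$, $T$ and $V$ are of type $FP_\infty$ \cite{BG,Br}, and each contains $\Z^m$ for every $m$.

\begin{corollary}
Thompson's groups $F$, $T$ and $V$, with word metrics from finite generating sets, do not have sFDC. In particular, they have neither FDC nor asymptotic property~C. \qed
\end{corollary}

\section{The coarse assembly map}

For each strong coarse homology theory $E$, the article \cite{BE2} constructs a second coarse homology theory $E\mathcal O^\infty\mathbf P$ and a natural transformation
\[
\mu_E\colon E\mathcal O^\infty\mathbf P\to\Sigma E,
\]
called the \emph{coarse assembly map}. We need two facts, both stated in section 1.2 of that article.
\begin{itemize}
\item The map $\mu_E$ is an equivalence on $X$ if $X_U$ has finite asymptotic dimension for a cofinal set of entourages $U$. In particular, it is an equivalence on discrete spaces.
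\item If $E$ is spectrum-valued and countably additive, and $X$ has bounded geometry, then $E\mathcal O^\infty\mathbf P(X)$ is the coarsified locally finite homology of $X$ with coefficients in the spectrum $\Sigma E(\mathrm{point})$.
\end{itemize}

The first fact and Theorem \ref{unique} give the following result.

\begin{corollary}
Let $E$ be a strong coarse homology theory with a compactly generated target. Then $\mu_E$ is an equivalence on every space that has sFDC at each scale. \qed
\end{corollary}

For example, this applies to coarse algebraic $K$-homology with coefficients in any additive category \cite{BEKW2}, and to any metric space with asymptotic property~C. No assumption of bounded geometry is needed.

\begin{corollary}
There is a strong, countably additive coarse homology theory whose coarse assembly map fails to be an equivalence on a space of bounded geometry with property~A.
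\end{corollary}

\begin{proof}
Let $E$ be the cofibre of $\tau\colon E_C\to E_K$, and let $X$ be a space from Theorem \ref{failure}. By Theorem \ref{theories}, the theory $E$ is strong and countably additive, and it vanishes on a point. By the second fact above, the domain of $\mu_E$ vanishes on $X$. But $E(X)\neq0$.
\end{proof}

\end{document}
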